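\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bary}{Bar}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
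\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}

\title[Homotopy groups of Hermitian Yang-Mills moduli spaces]{Homotopy groups of moduli spaces of Hermitian Yang-Mills connections on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a rank and a determinant on a smooth polarised complex surface. We prove that the moduli space of irreducible Hermitian Yang-Mills connections has the same homotopy groups as the space of all irreducible connections modulo gauge, in a range of degrees which grows without bound with the second Chern number. This is the homotopy form of the Atiyah-Jones conjecture for all projective surfaces. We also compute the homotopy groups of moduli spaces of stable sheaves in such a range. The main tool is a Lefschetz theorem for arbitrary perverse sheaves on the moduli space, in which the hyperplane is replaced by the locus of sheaves that are singular at a given point.
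\end{abstract}

\maketitle

\section{Introduction}

A central problem in gauge theory is to describe the space of all Hermitian Yang-Mills connections on a given bundle. Gluing produces such connections one family at a time. For example, Dervan-Sektnan use it to transport them to blowups \cite{DS}, and they suggest that their construction could refine Buchdahl's study of the moduli spaces \cite{Bu}. The main global prediction about these spaces is due to Atiyah-Jones \cite{AJ}: when the charge is large, solving the equation should impose no topological constraint in low degrees. Here we prove this prediction, for homotopy groups, on every projective surface.

Let $X$ be a smooth connected projective surface, $H$ an ample divisor and $\omega\in c_1(H)$ a K\"ahler metric. Fix an integer $r\geq 2$ and a holomorphic line bundle $L$, with its Hermitian Yang-Mills connection. Consider the smooth Hermitian bundle of rank $r$ with determinant $L$ and $c_2=n$. Let $\cB_n$ be the space of irreducible unitary connections inducing the given one on $L$, modulo gauge transformations of determinant one. Let $\cI_n\subset\cB_n$ be the subspace of Hermitian Yang-Mills connections. Adding a frame at a point $x\in X$ gives $PU(r)$-bundles $\tilde\cI_n\subset\tilde\cB_n$ over these spaces.

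\begin{thm}\label{mainthm}
For every $q$ there is an $n_0$ such that, for $n\geq n_0$, the inclusions $\cI_n\to\cB_n$ and $\tilde\cI_n\to\tilde\cB_n$ induce isomorphisms on $\pi_i$ for all $i\leq q$.
\end{thm}

There is no hypothesis on the Kodaira dimension or the fundamental group of $X$. The polarisation need not be generic, and $\cI_n$ may be singular.

Taubes proved a version of the conjecture in the limit $n\to\infty$ on every closed four-manifold \cite{Ta}. There the charge which must be added depends on the homotopy class under consideration, so no individual homotopy group is determined. On $S^4$ the conjecture is a theorem of Boyer-Hurtubise-Mann-Milgram \cite{BHMM}; see Kirwan \cite{Ki} for higher rank. Hurtubise-Milgram treated ruled surfaces \cite{HM}, and Gasparim treated rational surfaces by studying the effect of a blowup \cite{Ga}. On an arbitrary projective surface, Gieseker-Li and O'Grady proved connectedness for large $n$ \cite{GL,OG}, and Li computed the first two Betti numbers in rank two \cite{Li2}. The conjecture for other surfaces, and the computation of the fundamental group, are among the open problems in \cite[Section 6]{BGR}.

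Our proof passes through the corresponding statement for sheaves.

\begin{thm}\label{sheafthm}
Let $r\geq 1$. For every $q$ and all large $n$, the universal sheaf defines a $q$-connected map from the stack of Gieseker stable sheaves of rank $r$ with $c_2=n$ and an isomorphism $\det E\cong L$ to a component of $\Map(X,BSU)$. The moduli space $M^{st}(n)$ of these sheaves therefore satisfies
$$\pi_1(M^{st}(n))\cong H_1(X,\Z),\qquad \pi_i(M^{st}(n))\cong K^{-i}_{\mathrm{top}}(X)\quad\text{for } 3\leq i\leq q.$$
\end{thm}

\begin{cor}\label{pi1cor}
For large $n$, the group $\pi_1(\cI_n)$ is $H_1(X,\Z)$ if $r\geq 3$. If $r=2$, it is a central extension of $H_1(X,\Z)$ by a group of order at most two.
\end{cor}

Rank two really is different. If $X$ is simply connected, $r=2$ and $L$ is trivial, then $\pi_1(\tilde\cB_n)$ is $\Z/2$ when $X$ is spin and is trivial otherwise \cite[Chapter 5]{FU}. Thus for large charge the framed moduli space on a K3 surface has fundamental group $\Z/2$, while on its blowup at a point it is simply connected.

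Both theorems imply their analogues in homology with arbitrary local coefficients. In particular the Betti numbers of $M^{st}(n)$ stabilise, as predicted by Coskun-Woolf \cite{CW}. One cannot argue in the opposite direction, since a priori nothing is known about the fundamental groups or their action on higher homotopy groups. What gives us control of infinite covers, and of covers branched along the non-locally free sheaves, is the following result. Let $M(n)$ be the moduli space of slope stable sheaves $E$ with $H^2(\End_0E^{**})=0$. It is smooth, say of dimension $D$.

\begin{thm}\label{lefthm}
For all $q$ and $e$ there is an $n_0$ with the following property. Let $n\geq n_0$ and $y\in X$, and let $M_{\geq e}\subset M(n)$ be the locus of sheaves which need at least $e$ generators at $y$. Then for every perverse sheaf $\mathcal F$ on $M(n)$, the restriction
$$H^i(M(n),\mathcal F)\to H^i(M_{\geq e},\mathcal F)$$
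is an isomorphism for $i\leq q-D$.
\end{thm}

The strategy is the following. To prove Theorem \ref{lefthm} we restrict sheaves to a curve. Where the restriction is only mildly unstable, theta functions show that the moduli space is close to being affine. Where it is very unstable, we vary an elementary modification along the curve. The first idea builds on Li's use of the Lefschetz hyperplane theorem \cite{Li2}, and the second on O'Grady's method of reaching the boundary \cite{OG}. Theorem \ref{lefthm} shows that adding a singular point to a sheaf does not change the low homotopy groups of the moduli space, and the Serre construction then reduces Theorem \ref{sheafthm} to Hilbert schemes. Finally we remove the non-locally free sheaves by Vassiliev's method \cite{Va}, in the spirit of Aumonier's h-principle \cite{Au}. In rank two they form a divisor, and here we need Theorem \ref{lefthm} for complexes which are not local systems.

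We mention what is not proved here. The number $n_0$ in Theorem \ref{mainthm} is not explicit. We use projectivity throughout, so non-algebraic K\"ahler surfaces are not covered. Nor are other structure groups, for which we have no substitute for torsion-free sheaves.

\vspace{4mm}

\noindent {\bf Outline:} Section \ref{prelim} collects facts about moduli of sheaves and about depth. Section \ref{aux} proves vanishing results for three auxiliary varieties, which Section \ref{lefschetz} uses to prove Theorem \ref{lefthm}. Theorem \ref{sheafthm} is proved in Section \ref{sheaves}, and Theorem \ref{mainthm} in Section \ref{main}.

\section{Preliminaries on moduli spaces and depth}\label{prelim}

\subsection{Moduli of sheaves}
Our reference is \cite{HL}. We allow $r\geq1$ until Section \ref{main}, and we assume, as we may, that $\cO(1)=\cO(H)$ is very ample. All constants may depend on $X,H,r,L$. Let $\overline M(n)$ be the projective moduli space of Gieseker semistable sheaves of rank $r$, determinant $L$ and $c_2=n$. Its expected dimension is
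$$D=D(n)=2rn-(r-1)L^2-(r^2-1)\chi(\cO_X).$$
The length $k$ quotients of a rank $r$ bundle form a variety of dimension $(r+1)k$, and those supported at a given point form one of dimension $rk-1$ \cite{EL}.

\begin{definition}
Let $b\geq 0$ be an integer. A torsion-free sheaf $E$ of rank $r$ is \emph{$b$-good} if $\mu(G)<\mu(E)-b$ for all subsheaves $G$ with $0<\rk G<r$, and
$$H^0(\End_0(E^{**})\otimes K_X(b))=0.$$
We write $M^b=M^b(n)\subset\overline M(n)$ for the $b$-good locus, and $M=M^0$.
\end{definition}

Goodness depends only on $E^{**}$, and it is open in flat families. For the first condition this is Grothendieck's lemma. The second is constructible, and its failure persists under specialisation: a section over the generic point of a discrete valuation ring can be rescaled to give a non-zero section on the special fibre away from finitely many points. Since $\Ext^2(E,E)_0=0$ for $E\in M$, the variety $M$ is smooth of pure dimension $D$.

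\begin{lem}\label{codim}
For each $b$, we have $D-\dim(\overline M(n)\setminus M^b(n))\to\infty$ as $n\to\infty$.
\end{lem}

\begin{proof}
The complement is empty if $r=1$, so let $r\geq2$. The sheaves violating the first condition form a set of dimension at most $(2r-1)n+O(1)$ \cite[Section 3.A]{HL}. By \cite{GL} or \cite[Theorem B]{OG}, the stable bundles with $c_2=m$ violating the second form a set of dimension at most $D(m)-\epsilon(m)$, where $\epsilon(m)\to\infty$. By Bogomolov's inequality we may take $\epsilon$ bounded below. The sheaves of colength $k$ in such a bundle therefore have codimension at least $\epsilon(n-k)+(r-1)k$, which tends to infinity uniformly in $k$.
\end{proof}

Thus for large $n$ the stable locus has the expected dimension, and so is a local complete intersection \cite[Section 4.5]{HL}. Removing a closed subvariety of codimension $s$ from a local complete intersection does not change $\pi_i$ for $i\leq s-2$ \cite{HaL}. It is therefore enough to study $0$-good sheaves.

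Let $\fM$ be the stack of sheaves in $M$ with an isomorphism $\det E\cong L$. It is a $\mu_r$-gerbe over $M$, and we regard it as a space through the Borel construction. Fix $x\in X$ and bases of $L_x$ and $\cO(1)_x$. Let $N$ be the smooth variety of sheaves in $\fM$ which are locally free at $x$, together with a frame of $E_x$ of determinant one. The universal sheaf on $\fM\times X$ has a resolution by vector bundles
\begin{equation}\label{resolution}
0\to\cP_1\xrightarrow{\ \varphi\ }\cP_0\to\cE\to0,
\end{equation}
whose ranks we may increase at will by adding trivial summands. If $\varphi(y)$ has a kernel of dimension $d$ at $E$, then $\dim\Ext^1(\cO_y,E)=d$, and $E$ needs exactly $r+d$ generators at $y$.

For a finite set $S\subset X$, let $\cH$ be the bundle $\bigoplus_{y\in S}\Hom(\cP_1,\cP_0)_y$. For $d=(d_y)_{y\in S}$, let $\cH_d\subset\cH$ consist of the tuples with kernels of dimensions $d_y$. We write $M_d$, $\fM_d$ and $N_d$ for the loci where $\varphi$ lies in $\cH_d$.

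\begin{lem}\label{transverse}
For $E\in M$, the map $\Ext^1(E,E)_0\to H^0(\mathcal Ext^1(E,E))$ is onto, so the singularities of $E$ can be deformed independently. In particular $\varphi$ is transverse to each $\cH_d$, and $M_d$ is smooth of codimension $\sum d_y(d_y+r)$.
\end{lem}

\begin{proof}
We have $H^2(\End E)=H^2(\End E^{**})=H^2(\cO_X)$, which injects into $\Ext^2(E,E)$. The local-to-global sequence gives the first claim, as the trace part $H^1(\cO_X)$ maps to zero. The stalk $\mathcal Ext^1(E,E)_y$ surjects onto $\Hom(\ker\varphi(y),\operatorname{coker}\varphi(y))$, and the sum of these spaces is the normal space to $\cH_d$.
\end{proof}

For $u\in K(X)$, put $\lambda(u)=\det R\Gamma(X,\cE\otimes u)^{-1}$. This is a line bundle on $\fM$ whose $r$th power descends to $M$. It is trivial when $u$ is the class of a point, so for $u$ of rank zero it depends only on $\det u$. Put $\lambda=\lambda(\cO_H)$. By work of Le Potier and Li, a power of $\lambda$ is globally generated on $M$, and on a connected projective subvariety of $M$ where $\lambda$ is numerically trivial, both $E^{**}$ and the cycle of $E^{**}/E$ are constant \cite{Li1}, \cite[Section 8.2]{HL}.

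\subsection{Depth}
We use sheaves of vector spaces over a field $\kk$, and no bound will depend on $\kk$. Complexes on varieties are bounded below, with cohomology sheaves locally constant along a finite algebraic stratification. Stalks may have infinite dimension. For a locally closed subset $A$, we write $\cK_A$ for the extension by zero of $\cK|_A$.

\begin{definition}
A complex $\cK$ on $Y$ has \emph{depth at least $\delta$} if $\iota^!\cK$ lies in degrees $\geq\delta-\dim Z$ for every locally closed subvariety $\iota:Z\to Y$. A complex on a smooth variety of pure dimension is \emph{deep} if its depth is at least that dimension.
\end{definition}

This is the condition $\cK\in{}^pD^{\geq\delta}$. Local systems are deep, as is $\mathcal F[-\dim Y]$ for $\mathcal F$ perverse, and deep complexes lie in non-negative degrees. We need the following standard facts \cite[Sections 4.1, 4.2]{BBD}, \cite[Lemma 3.3]{Bei}. They follow from stratified Morse theory and require no finiteness of stalks \cite[Chapter 6]{Sch}. Suppose $\cK$ has depth at least $\delta$.

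\begin{enumerate}[(D1)]
\item For $Z$ closed, $H^i_Z(Y,\cK)=0$ for $i<\delta-\dim Z$. A functor $Rf_*$ lowers depth by at most the maximal fibre dimension of $f$.
\item If $f$ is affine, $Rf_!$ does not lower depth. So if $Y$ is affine, $H^i_c(Y,\cK)=0$ for $i<\delta$.
\item Smooth pullback raises depth by the relative dimension. Restriction to the zero set of a function lowers it by at most one.
\item If $Y$ is locally closed in a projective space and $\Lambda$ is a general linear subspace of codimension $s$, then $H^i(Y,\cK)\to H^i(Y\cap\Lambda,\cK)$ is injective for $i<\delta-s$.
\item Suppose $A$ is locally cut out by $s$ equations in a smooth variety of dimension $t$. The pullback of a deep complex under any morphism from $A$ has depth at least $t-s$.
\end{enumerate}

The last follows by applying (D3) to the graph. It shows that deep complexes pull back to deep complexes under all morphisms of smooth varieties.

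We will also use a simple way of changing the base. Suppose $\Gamma$ is proper over both $Y$ and $Y'$, and that $A\subset\Gamma$ is locally closed and maps homeomorphically onto a locally closed subset of $Y$. If $g:A\to Y'$ is the other projection, then
\begin{equation}\label{twobases}
H^*(Y,\cK_A)=H^*(Y',Rg_!(\cK|_A)),
\end{equation}
since both sides are the cohomology of the extension by zero to $\Gamma$.

Finally, a sequence of maps indexed by $n$ is an \emph{asymptotic equivalence} if, for each $q$, it is $q$-connected for large $n$. It is \emph{asymptotically acyclic} if, for each $q$ and large $n$, it induces isomorphisms on $H^{\leq q}$ for all local systems on the target, over all fields. In that case the pullback to the universal cover of the target is an integral homology isomorphism in a growing range. So the map on $\pi_1$ is onto with perfect kernel, and if that kernel is abelian, the Hurewicz theorem shows that the sequence is an asymptotic equivalence.

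\section{Auxiliary vanishing results}\label{aux}

In this section we study the varieties which will occur as fibres in Section \ref{lefschetz}. Say that a variety $A$ has \emph{level at least $u$} if $H^i_c(A,f^*\cK)=0$ for all $i<u$, all morphisms $f$ from $A$ to a smooth variety, and all deep $\cK$. Smooth affine varieties of dimension at least $u$ have this property, by (D2) and (D5). It passes to $A$ from the strata of a finite stratification, and from the fibres of any morphism with source $A$.

\begin{lem}\label{punctual}
Let $O=\C[[z,w]]$. The variety of submodules $E\subset O^r$ of colength $k$ with exactly $e$ minimal generators has level at least $e^{-1}\sqrt{k/r}-6$.
\end{lem}

\begin{proof}
Let $\mathfrak m$ be the maximal ideal; we may assume $k\geq2$. The automorphisms of $O/\mathfrak m^k$ which are trivial on $\mathfrak m/\mathfrak m^2$ form a unipotent group acting on this variety, and its orbits are affine spaces. By Rosenlicht's theorem the variety is stratified by pieces with geometric quotients, so it suffices to bound the dimension of the orbits from below.

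A derivation of $O$ induces an $O$-linear map $E\to O^r/E$. Let $J\subset\Hom_O(E,O^r/E)$ be the submodule generated by $\partial_z$ and $\partial_w$. The tangent space to the orbit is $\mathfrak m^2J$, of dimension at least $\dim J-6$. The module $E'=E+\partial_zE+\partial_wE$ satisfies $\dim E'/E\leq e\dim J$.

Choose a local monomial order, and let $\bigoplus I_j$ be the initial module of $E$. The initial module of $E'$ contains $\bigoplus((I_j:z)+(I_j:w))$. The dimensions of $(I_j:z)/I_j$ and $(I_j:w)/I_j$ are the height and width of the staircase of $I_j$, so their product is at least the colength of $I_j$. Some $I_j$ has colength at least $k/r$, and hence $\dim E'/E\geq\sqrt{k/r}$.
\end{proof}

\begin{lem}\label{alongcurve}
Let $F$ be a rank $r$ bundle near a smooth connected curve $C\subset X$, and let $C^\circ\subset C$ be affine and open. The variety of subsheaves $E\subset F$ of colength $k$ with $F/E$ supported on $C^\circ$ has level at least $k$.
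\end{lem}

\begin{proof}
A full flag of subbundles of $F|_C$ gives a filtration $F=F_0\supset F_1\supset\cdots$ with $F_{t+r}=F_t(-C)$, whose quotients $L_t=F_t/F_{t+1}$ are line bundles on $C$. Put $E_t=E\cap F_t$. Then $E_t/E_{t+1}=L_t(-Z_t)$ for effective divisors $Z_t$ on $C^\circ$, whose degrees $k_t$ sum to $k$. We stratify by these degrees and build $E_t$ by descending induction.

Given $E_{t+1}$, the part of $F_t/E_{t+1}$ killed by the ideal of $C$ is $E_{t+r}(C)/E_{t+1}$. It surjects onto $L_t(-Z_{t+r})$, with kernel $E_{t+r+1}(C)/E_{t+1}$ of length $k_{t+1}+\dots+k_{t+r}$. So $E_t$ is determined by an effective divisor $Z_t-Z_{t+r}$ on $C^\circ$ and a lift of $L_t(-Z_t)$ through this surjection. The lifts form an affine space whose dimension is that length. Thus step $t$ is a smooth affine morphism of relative dimension at least $k_t$, and each stratum is smooth and affine of dimension at least $k$.
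\end{proof}

For a non-empty compact semialgebraic set $Y$, let $\Bary_j(Y)$ be the compact semialgebraic set of probability measures on $Y$ supported on at most $j$ points. It has no reduced cohomology in degrees $\leq j-2$. Indeed, its complement in $\Bary_{j+1}(Y)$ is a bundle of open $j$-simplices, so restriction from $\Bary_{j+1}(Y)$ is onto in those degrees, while the inclusion is null-homotopic.

\begin{lem}\label{sections}
Let $G$ be a rank $r$ bundle on $C$, and suppose $U=H^0(G)$ has dimension at least $(r+1)j$, with $j\geq1$. Let $U^\circ$ be the set of nowhere vanishing sections. For every deep $\cK$ on $\pr(U)$, we have $H^i_c(U^\circ/\C^*,\cK)=0$ for $i<j$.
\end{lem}

\begin{proof}
Pull $\cK$ back to $U\setminus0$ and take its direct image on $U$. This is a deep complex $\cK'$. Let $\Sigma=U\setminus U^\circ$, and let $\cR\subset U\times\Bary_j(C)$ consist of the pairs $(\sigma,\mu)$ with $\sigma$ vanishing on the support of $\mu$. The fibres of $\cR\to\Bary_j(C)$ are linear subspaces of dimension at least $j$, so $H^i_c(\cR,\cK')=0$ for $i<j$. The map $\cR\to\Sigma$ is proper, with fibres of the form $\Bary_j(Y)$. Hence $H^i_c(\Sigma,\cK')=0$ for $i<j$.

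Applying (D2) to $U$, we find $H^i_c(U^\circ,\cK')=0$ for $i\leq j$. Passing to the base of a $\C^*$-bundle lowers the first degree of non-zero compactly supported cohomology by exactly one.
\end{proof}

\section{Lefschetz theory}\label{lefschetz}

This section is devoted to the following statement. It implies Theorem \ref{lefthm}, since the complement of $M_{\geq e}$ is a union of boundedly many strata $M_d$.

\begin{thm}\label{vanishing}
Fix $q$, $p\geq1$ and $d\in\Z_{\geq0}^p$. There is an $n_0$ such that
$$H^i(M(n),\cK_{M_d})=0$$
for all $i\leq q$ and $n\geq n_0$, all sets $S$ of $p$ points, and all deep complexes $\cK$ on $M(n)$.
\end{thm}

We will use a smooth curve $C\in|aH|$ through $S$, where $a$ is large in terms of $p$ and $q$ only. In particular $C^2>r$. Put $c=aH^2$, so that $C^2=ac$. Comparing slopes and using $\End(E'^{**})\subset\End(E^{**})(C)$ gives the following.
\begin{equation}\label{sandwich}
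\begin{gathered}
\text{If $E(-C)\subset E'\subset E$ and one of $E,E'$ is $(b+c)$-good,}\\
\text{then the other is $b$-good.}
\end{gathered}
\end{equation}

\subsection{Lefschetz theory on the tame locus}
Call a rank $r$ bundle $F$ on $C$ \emph{tame} if there is a line bundle $V$ with $h^1(F\otimes V)=0$ and $\chi(F\otimes V)<C^2$, and \emph{wild} otherwise. Twisting by a general point lowers a non-zero $h^1$ and raises $\chi$ by $r$. So a wild bundle satisfies
\begin{equation}\label{wild}
\chi(F\otimes V)+r\,h^1(F\otimes V)\geq C^2\quad\text{for every line bundle }V.
\end{equation}

Tameness is open, and the tame bundles of degree $L\cdot C$ are bounded. Choose $m$, depending only on $a$, so that $F(m)$ is globally generated with $h^1=0$ for all of them, and put $\nu=\chi(F(m))$. Tame bundles with a basis of $H^0(F(m))$ are parametrised by a smooth open subset $R$ of a Quot scheme, whose dimension depends only on $a$. Choosing such a basis up to scale defines a principal $PGL_\nu$-bundle $\hat M$ over the locus in $M^b$ where $E|_C$ is a tame bundle, and a morphism $\hat M\to R$.

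We call a morphism $g:A\to M^b$ \emph{tame} if it lands in this locus and $A\times_{M^b}\hat M\cong\hat M\times_RR_0$ over $\hat M$ for some variety $R_0\to R$. In other words, $A$ is defined by data on $E|_C$.

\begin{prop}\label{tame}
Let $b\geq c$, and let $n$ be large in terms of $a,b,q$. Suppose $g:A\to M^b$ is tame, $f$ is a morphism from $A$ to a smooth variety, and $\cK$ is deep on that variety. Then $H^i(M^b,Rg_!f^*\cK)=0$ for $i\leq q$.
\end{prop}

\begin{proof}
By the Leray spectral sequence, replacing $A$ by a principal $PGL_\nu$-bundle over it raises the first degree of non-zero cohomology by exactly $\nu^2-1$. After increasing $q$, we may thus assume $A=\hat M\times_RR_0$. By Noetherian induction we may assume that $R_0$ is smooth, connected and affine, and we may shrink it further. Let $F_\rho$, for $\rho\in R_0$, be the corresponding bundles. A point of $A$ is a triple $(E,\rho,\alpha)$, where $\alpha:E|_C\to F_\rho$ is an isomorphism up to scale. Schemes of isomorphisms are affine over their base, so $g$ is affine.

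After shrinking $R_0$, choose $V$ with $h^1(F_\rho\otimes V)=0$ for all $\rho$ and with $k=\chi(F_\rho\otimes V)$ satisfying $0<k<C^2$. For a given $\rho$, there are distinct points $y_1,\dots,y_k$, and a linear form on the fibre at each, which together separate $H^0(F_\rho\otimes V)$. If $Q$ is a line bundle on $C$ of large degree, depending only on $a$, these forms are the values of a homomorphism $\beta_\rho:F_\rho\to Q$. Shrinking again, we obtain a family $\beta_\rho$ for which
\begin{equation}\label{evaluation}
H^0(F_\rho\otimes V)\longrightarrow\bigoplus_{j=1}^k(Q\otimes V)_{y_j}
\end{equation}
is an isomorphism for all $\rho\in R_0$.

We next pass to a compact slice. Let $T\subset\overline M$ be a general linear section of codimension $D-t$, where $t$ is fixed. For large $n$, Lemma \ref{codim} shows that $T$ is a smooth projective subvariety of $M^b$ of dimension $t$. By (D5), the complex $f^*\cK$ has depth at least $D-\dim R$ on $A$, and at least $t-\dim R$ on $A_T=g^{-1}(T)$. By (D2) and (D4), it suffices to prove that $H^i_c(A_T,f^*\cK)=0$ for $i\leq q$ when $t$ is large in terms of $a$ and $q$.

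Any connected projective subvariety of $T$ on which $\lambda$ is numerically trivial has dimension at most $t/2$. To see this, note that $E^{**}/E$ has constant length $l$ and a constant number $s$ of support points on it. The sheaves with these invariants have codimension at least $rl-s$ in $M^b$, so they meet $T$ in dimension at most $t-(rl-s)$. On the other hand, those with given double dual and cycle have dimension at most $rl-s$.

Let $P\to T$ be the projective scheme of pairs $(E,[\phi])$ with $0\neq\phi\in\Hom(E,Q)$. We claim that $\lambda\otimes\cO_P(c)$ is semiample. Here and below, line bundles are defined on the gerbe, and we take $r$th powers to descend them. At a given point, $E'=\ker\phi$ is slope stable by \eqref{sandwich}. By Mehta-Ramanathan, it restricts to a semistable bundle on a general $C'\in|a'H|$ for suitable $a'$. By \cite{Fa}, there is a non-zero bundle $W$ on $C'$ with $H^*(E'\otimes W)=0$. The shifted cone of
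$$R\Gamma(C',\cE\otimes W)\longrightarrow H^0(C\cap C',Q\otimes W)\otimes\cO_P(1)$$
is a perfect complex of rank zero in degrees $0$ and $1$ on all of $P$. Its determinant is a section of $(\lambda\otimes\cO_P(c))^{a'\rk W}$ which is non-zero at the given point. This proves the claim.

In the same way, the map $R\Gamma(C,\cE\otimes V)\to\bigoplus_j(Q\otimes V)_{y_j}\otimes\cO_P(1)$ gives a section $\theta$ of $\lambda^a\otimes\cO_P(k)$. We have
$$(\lambda^a\otimes\cO_P(k))^c=\lambda^{C^2-k}\otimes(\lambda\otimes\cO_P(c))^k.$$
Since $k<C^2$, this bundle is semiample, and $\lambda$ is numerically trivial on the fibres of the associated morphism. Hence $P_\theta=\{\theta\neq0\}$ is proper over an affine variety, with fibres of dimension at most $t/2+c'$. Here $c'$ bounds $\dim\Hom(E,Q)$ on $P_\theta$. It depends only on $a$, because $\Hom(E,K_C\otimes V^{-1})=0$ there.

By \eqref{evaluation}, the map $(E,\rho,\alpha)\mapsto(E,[\beta_\rho\alpha])$ sends $A_T$ to $P_\theta$. It is affine since $g$ is. Now (D1) and (D2) give $H^i_c(A_T,f^*\cK)=0$ for $i<t/2-c'-\dim R$.
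\end{proof}

\subsection{Lefschetz theory along a curve}
Elementary modifications change the parameter $b$, so we need a weak notion of vanishing. Consider vector spaces $U_b$ with restriction maps $U_b\to U_{b'}$ for $b\leq b'$, which also depend on $n$ and on the data $S,C,\cK$. We call them \emph{null} if for each $b$ there are $b'$ and $n_0$, independent of these data, such that $U_b\to U_{b'}$ vanishes for $n\geq n_0$. This property is preserved by subquotients and extensions.

Let $M_C\subset M$ be the open set of sheaves which are locally free along $C$.

\begin{prop}\label{curve}
If $a$ is large in terms of $q$, then $H^i(M^b,\cK_{M_C})$ is null for $i\leq q$ and deep $\cK$.
\end{prop}

\begin{proof}
Choose a line bundle $Q$ on $C$ so that $\chi_0=\chi(E|_C\otimes K_C\otimes Q^{-1})$ satisfies
$$C^2-r(q+2)<\chi_0\leq C^2-r(q+1).$$
By Serre duality and \eqref{wild}, the number $h(E)=\dim\Hom(E,Q)$ exceeds $q$ when $E|_C$ is wild. Let $\pi:P\to M$ be the projective scheme of pairs $(E,[\phi])$ with $0\neq\phi\in\Hom(E,Q)$, and put $P^b=\pi^{-1}(M^b)$. We may assume $b\geq c$.

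The Leray spectral sequence for $H^*(P^b,\pi^*\cK_{M_C})$ has non-zero terms
$$E_2^{i,2j}=H^i(M^b,\cK_{M_C\cap\{h>j\}}).$$
For $j\leq q$ the inclusion of $M_C\cap\{h\leq j\}$ is tame. So Proposition \ref{tame} identifies $E_2^{i,2j}$ with $H^i(M^b,\cK_{M_C})$ for $i,j\leq q$. Differentials into $E_2^{i,0}$ come from smaller values of $i$. By induction on $i$, it therefore suffices to show that $H^i(P^b,\pi^*\cK_{M_C})$ is null for $i\leq q$.

The image of $\phi$ is $Q(-Z)$ for an effective divisor $Z$ on $C$. Stratify $P$ by $k=\deg Z$. On each stratum the kernels $E'=\ker\phi$ form a flat family, with determinant $L(-C)$ and with $c_2=n-k+O(1)$. Let $P'\subset P^b$ be the set where $E'$ is $(b+c)$-good. It contains $P^{b+2c}$, by \eqref{sandwich}.

Over a discrete valuation ring, the kernel of a family of maps $\phi$ is a flat family of torsion-free sheaves. Its special fibre has the same double dual as the kernel of the special map. So the constructible set $P'$ is open, and it is enough to prove
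\begin{equation}\label{goal}
H^i(P',\pi^*\cK_{M_C})=0\quad\text{for $i\leq q$ and large $n$.}
\end{equation}

Let $P'_k$ be a stratum of $P'$. Taking the kernel maps it to the moduli space $M'$ of $(b+c)$-good sheaves with the invariants of $E'$. The closure of the graph is proper over $P'$, by the last paragraph. It is also proper over $M'$. Indeed, suppose $E'$ extends over a discrete valuation ring. Extend $E\subset E'(C)$ with flat quotient, and rescale $\phi$ so that it extends with $\phi_0\neq0$. Then $E'_0\subset E_0\subset E'_0(C)$, and $E'_0\subset\ker\phi_0$ has finite colength, since the determinants agree. Hence $(E_0,[\phi_0])\in P'$.

Let $A=P'_k\cap\pi^{-1}(M_C)$, with its map $g$ to $M'$. By \eqref{twobases}, we must show that $H^i(M',Rg_!\pi^*\cK)=0$ for $i\leq q$. We have
$$\Ext^1(Q(-Z),E')=H^0(G),\qquad G=E'(C)|_C\otimes Q(-Z)^{-1}.$$
The extension given by $\sigma\in H^0(G)$ is locally free along $C$ if and only if $E'$ is and $\sigma$ vanishes nowhere. So $A$ is the variety of such triples $(E',Z,[\sigma])$. For these $E'$, every non-zero $\sigma$ gives a torsion-free sheaf in $M^b$. Thus the map to $M^b$ from the fibre of $A$ over $(E',Z)$ extends to $\pr(H^0(G))$. By Lemma \ref{sections}, that fibre contributes nothing in degrees $\leq q$ provided
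\begin{equation}\label{enough}
h^0(G)\geq(r+1)(q+1).
\end{equation}

Riemann-Roch and adjunction give
$$\chi(G)=\chi_0-C^2-rC\cdot K_X+rk\geq r(k-q-2-C\cdot K_X).$$
So \eqref{enough} holds whenever $k$ is large in terms of $a$ and $q$. If $E'|_C$ is wild, then \eqref{wild} gives
$$r\,h^0(G)\geq C^2+(r-1)\chi(G)\geq C^2-r(r-1)(q+2+C\cdot K_X).$$
The right hand side grows quadratically in $a$, so for large $a$ we have \eqref{enough} in this case too.

What remains is the part of $A$ where $k$ is bounded and $E'|_C$ is tame. This is tame over $M'$, and here $c_2(E')\to\infty$ with $n$. Proposition \ref{tame}, for the determinant $L(-C)$ and with $f=\pi$, now gives \eqref{goal}.
\end{proof}

\subsection{Lefschetz theory at points}

\begin{proof}[Proof of Theorem \ref{vanishing}]
We first show that $H^i(M^b,\cK_{M_d})$ is null. Let $A_k\subset M_d\cap M^b$ be the stratum where the part of $E^{**}/E$ supported on $C$ has length $k$. Let $\Gamma$ parametrise the inclusions $E\subset F$ of colength $k$ with $F\in M^b(n-k)$ and $F/E$ supported on $C$. It is proper over $M^b(n-k)$. It is also proper over $M^b(n)$, as one sees by taking flat limits of $F$ in $E(kC)$. Over $A_k$ the sheaf $F$ is unique, and is locally free along $C$. So we obtain $g:A_k\to M_C(n-k)$, and \eqref{twobases} gives
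$$H^i(M^b(n),\cK_{A_k})=H^i(M^b(n-k),Rg_!\cK).$$

A fibre of $g$ is stratified by products of $p$ varieties as in Lemma \ref{punctual}, with $e=r+d_y$, and one as in Lemma \ref{alongcurve}, with $C^\circ=C\setminus S$. Some factor has colength at least $k/(p+1)$. Thus if $k$ is large in terms of $p,q,d$, the fibres have level greater than $q$, and the groups above vanish for $i\leq q$.

For the remaining $k$, we claim that $Rg_!\cK$ is deep on $M_C(n-k)$. This is a local question. On the thickened curve $kC$, a large twist of $F$ has $r-1$ everywhere independent sections, and these persist for nearby $F$. As the determinant is fixed, the family is then locally constant over each affine open subset of $kC$. So, locally on the base, $A_k$ is stratified by products of the base with smooth affine varieties. The claim follows from (D5) and (D2). The direct image of this complex on $M(n-k)$ is deep, and Proposition \ref{curve} applies to it. This proves nullity.

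It remains to show that, for fixed $b$ and large $n$, restriction from $M$ to $M^b$ is injective on $H^{\leq q}(\cK_{M_d})$. Let $Z=M\setminus M^b$, and consider a stratum $M_e$ meeting the closure of $M_d$. By Lemma \ref{transverse}, near $M_e$ the set $M_d$ is the preimage, under a smooth map, of the tuples of maps $\C^{e_y}\to\C^{e_y+r}$ with kernels of dimensions $d_y$. That variety is a bundle over a product of Grassmannians with fibre $\prod GL_{e_y-d_y}$. It is therefore stratified by smooth affine varieties of dimension at least $|e-d|^2=\sum(e_y-d_y)^2$.

It follows that $\cK_{M_d}$ has depth at least $\dim M_e+|e-d|^2$ near $M_e$. Its cohomology with supports in $Z\cap M_e$ thus vanishes below degree
$$|e-d|^2+\dim M_e-\dim(Z\cap M_e).$$
This exceeds $q$ for all but finitely many $e$, and for those it does so when $n$ is large, by Lemma \ref{codim}.
\end{proof}

We now derive the consequences needed later. Let $Y$ be either $\fM$ or $N$, and in the second case assume $x\notin S$. Let $\cZ_S$ parametrise sheaves $E\in Y(n)$ with a surjection $E\to\cO_y$ for each $y\in S$. It is smooth by Lemma \ref{transverse}. Passing to the kernel identifies it with the space of $E'\in Y(n+p)$ with a non-zero class in each $\Ext^1(\cO_y,E')$. This gives the Hecke correspondence
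\begin{equation}\label{hecke}
Y(n)\xleftarrow{\ \pi_-\ }\cZ_S\xrightarrow{\ \pi_+\ }Y(n+p).
\end{equation}

\begin{prop}\label{consequences}
Fix $p,q,d$. For large $n$, uniformly in $S$, the following maps induce isomorphisms on $H^{\leq q}$.
\begin{enumerate}[(i)]
\item The maps $\pi_\pm$, for all local systems on the target, and for all deep complexes when $Y=\fM$.
\item The map $\varphi:Y_d\to\cH_d$, for all local systems pulled back from $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cK$ be one of these coefficient systems, and let $f:Y\to M$ be the projection. Then $Rf_*\cK$ is deep, and $Rf_*(\cK_{Y_d})=(Rf_*\cK)_{M_d}$. For $\fM$ this is proper base change. For $N$ it follows from Lemma \ref{transverse}, which makes $M$ locally a product, with $f$ pulled back from one factor and $M_d$ from the other. So Theorem \ref{vanishing} holds for $\cK$ on $Y$.

Suppose that for each $y\in S$ we have a morphism $\mathcal A_y\to\mathcal A'_y$ of complexes in non-negative degrees, and that $\mathcal A_y$ has constant cohomology sheaves. Suppose also that each cohomology sheaf of the cone is constant on the strata $\{\dim\ker\varphi(y)=e\}$, and vanishes when $e$ is large in terms of the degree. The cone of $\bigotimes\mathcal A_y\to\bigotimes\mathcal A'_y$ is filtered by tensor products in which a non-empty set of factors are cones and the others are $\mathcal A_y$. Applying Theorem \ref{vanishing} to the subsets of $S$, we see that this morphism induces isomorphisms on $H^{\leq q}(Y,\cK\otimes-)$.

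For (i), retract $\cZ_S$ onto its unit vectors, which makes $\pi_\pm$ proper. Take $\mathcal A_y=\kk$, and let $\mathcal A'_y$ be the direct image of $\kk$ for the single point $y$. The fibres are spheres of dimension $2(e+r)-1$ or $2e-1$, so the hypothesis holds.

For (ii), let $\mathcal G_y$ be the direct image of $\kk$ under the inclusion $\cH_{d_y}\to\cH$ for the single point $y$. Take $\mathcal A_y$ to be its direct image on $Y$, and $\mathcal A'_y=\varphi^*\mathcal G_y$. By transversality, the two tensor products compute the cohomology of $\cH_d$ and of $Y_d$. The stalk of $\mathcal A'_y$ is the cohomology of the space of maps $\C^e\to\C^{e+r}$ with kernel of dimension $d_y$. For $e\geq d_y$ this space is homotopy equivalent to
$$\bigl(U(e)\times U(e+r)\bigr)/\bigl(U(d_y)\times U(e-d_y)\times U(d_y+r)\bigr).$$
The stalk of $\mathcal A_y$ is the same with $e$ replaced by $\rk\cP_1$. The connectivity of the inclusion between these spaces tends to infinity with $e$. Constancy follows from equivariance, as the groups and their stabilisers are connected.
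\end{proof}

\section{The homotopy type of moduli of sheaves}\label{sheaves}

Let $\cT=\Map(X,BSU)$, and let $\cT_*$ be the subspace of maps based at $x$. The class $[\cE]-[L]-(r-1)$ defines maps
$$\kappa:\fM\to\cT,\qquad\kappa:N\to\cT_*.$$
We regard them as maps to the component determined by $c_2$. Homotopy classes of maps from a space $T$ to $\cT$ or $\cT_*$ are determined by the corresponding classes in $K_{\mathrm{top}}(T\times X)$. Translations, and tensoring by a line bundle on $X$, are homotopy equivalences of both spaces.

\begin{lem}\label{framing}
The map $\fM\to\cT$ is an asymptotic equivalence if and only if $N\to\cT_*$ is. Moreover, for $S=\{y\}$, the map $\pi_-$ in \eqref{hecke} is an asymptotic equivalence. So is $\pi_+$, provided $\pi_1(Y(n))$ is abelian for large $n$.
\end{lem}

\begin{proof}
Take $S=\{x\}$ and $d=0$. The open subsets $\fM_0\subset\fM$ and $\cH_0\subset\cH$ have complements of codimension at least two, so both have fundamental group $\pi_1(\fM)$. By Proposition \ref{consequences}(ii), $\fM_0\to\cH_0$ is an asymptotic equivalence. Now pass to the bundles of unimodular frames of the cokernel. Over $\fM_0$ this is $N$. Over $\cH_0$ it is equivalent to the bundle of unimodular isomorphisms $(\cP_1)_x\oplus\C^r\to(\cP_0)_x$ on $\fM$, which approximates the homotopy fibre of $\fM\to BSU$ as $\rk\cP_1\to\infty$. Since $\cT_*$ is the fibre of $\cT\to BSU$, the first statement follows.

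Both $\pi_\pm$ are asymptotically acyclic by Proposition \ref{consequences}(i). Outside a subset of $Y(n)$ of codimension at least two, whose preimage is nowhere dense, $\pi_-$ is a bundle with fibre $\C^r\setminus0$. So its kernel on $\pi_1$ is cyclic, and it is an asymptotic equivalence. The last statement follows, since $\pi_1(\cZ_y)$ is then abelian.
\end{proof}

\begin{lem}\label{serresections}
Let $E_t$ be a flat family of torsion-free sheaves of rank $\rho\geq2$, and let $T$ be a compact semialgebraic subset of the parameter variety. For all large $m$ there is a continuous family of injections $s_t:\cO(-m)^{\rho-1}\to E_t$, for $t\in T$, with torsion-free cokernels. If the $E_t$ are locally free and framed at $x$, we may take $s_t(x)$ to be the first $\rho-1$ vectors of the frame.
\end{lem}

\begin{proof}
Since $\Ext^1(\cO_y,\cO(-m))=0$, it is enough that $s_t$ does not drop rank along a curve. Fix $j$, and take $m$ so large that sections of $E_t(m)$ take arbitrary values at any $j+1$ points. Consider tuples $(s,z_1,\dots,z_j)$, where $s$ drops rank at the distinct points $z_i\neq x$ of the locally free locus. Dropping rank has codimension two, so these tuples have the same dimension as the space of all $s$. A map dropping rank along a curve lies in a $j$-dimensional family of tuples. So such maps have codimension at least $j$. For $2j>\dim T$ they are avoided by a general section over $T$.
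\end{proof}

\subsection{Rank one}
Here $\fM$ is the Hilbert scheme $X^{[n]}$, and we may assume that $L$ is trivial. We use the following theorem of Friedlander-Haesemeyer-Walker \cite[Theorem 3.7]{FHW}; see \cite{FW} for the model used here. The group completion of the space of morphisms from the surface $X$ to Grassmannians maps to $\Map(X,\Z\times BU)$ by an isomorphism on $\pi_i$ for all $i\geq1$.

\begin{prop}\label{rankone}
The map $\kappa:X^{[n]}\to\cT$ is an asymptotic equivalence.
\end{prop}

\begin{proof}
We first show that $\kappa$ is injective on integral homology, by the diagonal argument of Ellingsrud-Str\o mme \cite{ES}; compare \cite{GT}. On $X^{[n]}\times X^{[n]}$, let $V_j$ be the vector bundle with fibre $H^0(\cP_j^*\otimes\cO_{Z_2})$, where $\cP_\bullet$ resolves $I_{Z_1}$. The map $V_0\to V_1$ has kernel $\Hom(I_{Z_1},\cO_{Z_2})$. Its cokernel is a quotient of the rank $n$ bundle $W$ with fibre $H^0(\mathcal Ext^1(I_{Z_1},\cO_X))$. A partition of unity lifts this quotient to a smooth map $W\to V_1$.

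The kernel of the surjection $V_0\oplus W\to V_1$ is a smooth bundle of rank $2n$. It has a section, given by $I_{Z_1}\to\cO_{Z_2}$, which vanishes exactly on the diagonal. Its derivative there in the first variable is the inclusion of the tangent space $\Hom(I_Z,\cO_Z)$, so it is transverse. The diagonal therefore has class $c_{2n}(V_0-V_1+W)$. The class $V_0-V_1$ is the pushforward along $X$ of $[I_{Z_1}]^*(1-[I_{Z_2}])$. So the class of the diagonal is pulled back under $\mathrm{id}\times\kappa$. Slant product with it is Poincar\'e duality, which thus factors through $\kappa_*$. This proves injectivity.

Next fix $q$. Group completion localises homology at $\pi_0$. By the quoted theorem, there is thus a family of vector bundles over a compact semialgebraic set $T$ which surjects onto $H_{\leq q}$ of a component of $\Map(X,BU)$. Adding the inverse of the determinant gives a family $E_t$ with trivial determinant which does the same for $\cT$. By Lemma \ref{serresections},
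$$[E_t]=(\rho-1)[\cO(-m)]+[I_{Z_t}((\rho-1)m)]$$
for a continuous family $Z_t$, whose length tends to infinity with $m$. So $\kappa_*$ is onto in degrees $\leq q$ for arbitrarily large $n$. Now $\pi_1(X^{[n]})=H_1(X,\Z)$ for $n\geq2$ \cite[Section 6]{Bea}, so both maps in \eqref{hecke} are asymptotic equivalences. They commute with $\kappa$ up to translation. Hence $\kappa_*$ is an isomorphism in degrees $\leq q$ for all large $n$.

Finally, let $y$ vary. By Lemma \ref{transverse}, the projective manifolds $\cZ_y/\C^*$ form a smooth family, so the $\cZ_y$ form a fibre bundle $\cZ\to X$. The map $\cZ\to X^{[n]}\times X$ is an asymptotic equivalence on fibres, and hence is one itself. For $\gamma\in\pi_1(X)$, the element $(1,\gamma)$ of $\pi_1(\cZ)$ therefore acts trivially on the image of $\pi_i(\cZ_y)$, for $i\leq q$. Under $\pi_+$ this element goes to $[\gamma]\in H_1(X,\Z)$, and $\pi_i(\cZ_y)$ maps onto $\pi_i(X^{[n+1]})$. So the fundamental group of $X^{[n+1]}$ acts trivially on these groups. Since $\cT$ is an H-space, the Whitehead theorem for simple spaces, applied to Postnikov truncations, completes the proof.
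\end{proof}

\subsection{Higher rank}
Let $r\geq2$. For large $m$, put $A=\cO(-m)^{r-1}$ and $L'=L((r-1)m)$, and consider extensions
$$0\to A\to E\to I_Z\otimes L'\to0.$$
Let $U\subset(X\setminus x)^{[\ell]}$ be the open set of subschemes lying on no curve in $|K_X\otimes L'(m)|$. Over $U$ the groups $\Hom$ and $\Ext^2$ from $I_Z\otimes L'$ to $A$ vanish, so the extension classes $\xi$ form a vector bundle. Adding a lift to $E_x$ of the basis of $L'_x$, we obtain an affine bundle over $U$ which parametrises framed sheaves. Let $\cW$ be the open subset where $E$ is $0$-good. It maps to $N(n)$, where $n-\ell$ depends only on $m$.

\begin{lem}\label{serrespace}
For fixed large $m$, the map $\cW\to(X\setminus x)^{[\ell]}$ is an asymptotic equivalence as $\ell\to\infty$.
\end{lem}

\begin{proof}
At a reduced point $z$ of $Z$, the local class $\xi(z)$ lies in $A_z$ tensored with a line. We claim that there is an integer $m'$, independent of $\ell$, such that if $E$ is not $0$-good, then
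\begin{equation}\label{eta}
\eta(z)\xi(z)=0\text{ at all reduced $z\in Z$, for some $0\neq\eta\in\Hom(A,\cO(m'))$.}
\end{equation}

Suppose first that $G\subset E$ has $0<\rk G<r$ and $\mu(G)\geq\mu(E)$. As $m$ is large, $G\not\subset A$. So $G\cap A$ has rank at most $r-2$, and away from a finite set the image of $G$ is $L'(-\Gamma)$ for an effective divisor $\Gamma$. The degrees of $G\cap A$ and $L'(-\Gamma)$ are bounded above and their sum is bounded below, so both are bounded. By Grothendieck's lemma there is a non-zero $\eta$, with $m'$ bounded, which vanishes on $G\cap A$ and along $\Gamma$. The pushout $\eta_*\xi$ splits away from $\Gamma$ and a finite set. By Hartogs' theorem its local classes vanish off $\Gamma$, and \eqref{eta} follows.

Suppose next that $0\neq\theta\in H^0(\End_0(E^{**})\otimes K_X)$. If $\xi(z)\neq0$, then $E$ is locally free at $z$ and $E\to L'$ vanishes there. So the induced map $A\to L'\otimes K_X$ vanishes at $z$, and if this map is non-zero it provides $\eta$. Otherwise $\theta$ preserves $A$, and acts on the quotient by some $\theta'\in H^0(K_X)$. Then $\theta-\theta'$ is a non-zero map $E\to A\otimes K_X$. It is non-zero on $A$, because $\Hom(L',A\otimes K_X)=0$. The pushout of $\xi$ along this restriction splits, so a component of it provides $\eta$. This proves the claim.

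Now fix $j$. Outside a subset of codimension at least $(\ell-2j)/2$, the subscheme $Z$ has $2j$ reduced points, which we label locally. Outside a subset of codimension at least $j-h^0(K_X\otimes L'(m))$, the first $j$ lie on no curve in $|K_X\otimes L'(m)|$. In that case $Z\in U$, and the local classes at the other $j$ points can be prescribed freely. Each of these points imposes a non-trivial condition for a given $\eta$. So \eqref{eta} holds in codimension at least $j-\dim\Hom(A,\cO(m'))$. As $j$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sheafthm}]
By Lemma \ref{framing} and Proposition \ref{rankone}, it suffices to show that $N\to\cT_*$ is an asymptotic equivalence for $r\geq2$. On $\cW\times X$ we have $[\cE]=[A]+[I_Z][L']$. By Lemma \ref{serrespace} and the rank one case, the composition
\begin{equation}\label{composition}
\cW\to N\to\cT_*
\end{equation}
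is an asymptotic equivalence for each fixed large $m$. So we only need to show that, given $q$, there is an $m$ for which $\cW\to N(n)$ is onto on $\pi_{\leq q}$ for all large $n$.

Suppose that for all $n\geq n_1$ and $y\neq x$, the map $\pi_-:\cZ_y\to N(n)$ is bijective on $\pi_{\leq q}$ and $\pi_+$ is onto on $\pi_{\leq q}$. Choose a compact semialgebraic set $T\subset N(n_1)$ which is a deformation retract, and apply Lemma \ref{serresections} to it. This fixes $m$ and gives surjections $E_t\to I_{Z_t}\otimes L'$, normalised by the last vector of the frame. By compactness, there is a neighbourhood of $x$ which misses all $Z_t$. For distinct points $y_1,\dots,y_j\neq x$ in it, put
$$E^j_t=\ker\Bigl(E_t\to\bigoplus_{i=1}^jL'_{y_i}\Bigr).$$
The family $E^j_t$ is obtained from $E^{j-1}_t$ by lifting it to $\cZ_{y_j}$ and applying $\pi_+$. By induction, it defines a map $T\to N(n_1+j)$ which is onto on $\pi_{\leq q}$. If $j$ is large and the points are general, they lie on no curve in $|K_X\otimes L'(m)|$. Then this map factors through $\cW$, as required.

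For $q=1$, our supposition holds by Lemma \ref{framing} and the acyclicity of $\pi_+$. We conclude from \eqref{composition} that $N(n)$ is connected with abelian fundamental group for large $n$. By Lemma \ref{framing}, the supposition then holds for every $q$. This proves the statement about the stack.

For the moduli space we use the fibration $B\mu_r\to\fM\to M$. A loop in $B\mu_r$ gives the family $E\otimes\Lambda$, with $\Lambda$ a flat line bundle on the circle. This family is topologically constant, so the loop is trivial in $\pi_1(\cT)$. Thus $\pi_1(M)=\pi_1(\cT)=H^3(X,\Z)\cong H_1(X,\Z)$. For $3\leq i\leq q$ we have $\pi_i(M)=\pi_i(\cT)=K^{-i}_{\mathrm{top}}(X)$.
\end{proof}

\section{Proof of the main result}\label{main}

It remains to pass from sheaves to bundles. Let $r\geq2$, and let $B\subset N$ be the locally free locus. The Hitchin-Kobayashi correspondence is a homeomorphism from $\cI_n$ to the moduli space of slope stable bundles \cite{LT}. By the discussion after Lemma \ref{codim}, we may therefore replace $\tilde\cI_n$ by $B$. The space $\tilde\cB_n$ is weakly equivalent to a component of the space of based lifts of $L:X\to BU(1)$ to $BU(r)$, and $B\to\tilde\cB_n$ classifies the universal framed bundle \cite[Section 5.1]{DK}.

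Pull the resolution \eqref{resolution} back to $N\times X$. Let $\cV$ be the space of pairs $(E,\psi)$, where $E\in N$ and $\psi:\cP_1\to\cP_0$ is a continuous, everywhere injective bundle map on $\{E\}\times X$ with $\psi(x)=\varphi(x)$. Taking the cokernel gives a map $\cV\to\tilde\cB_n$ covering $\kappa:N\to\cT_*$. The space of injections $\C^j\to\C^{j+r}$ approximates the fibre $U/U(r)$ of $BU(r)\to BU$. So if we take $\rk\cP_1\geq n$, the resulting square is homotopy cartesian in a growing range. By Section \ref{sheaves}, $\cV\to\tilde\cB_n$ is an asymptotic equivalence. We must show the same for $\varphi:B\to\cV$.

\begin{prop}\label{vassiliev}
For each $q$ and large $n$, we have $H_i(\cV,B;\cL)=0$ for all $i\leq q$ and all local systems $\cL$ pulled back from $N$.
\end{prop}

\begin{proof}
We may assume $q\geq1$. Let $W$ be a finite-dimensional real vector space of smooth semialgebraic sections of $\Hom(\cP_1,\cP_0)$ which vanish on $N\times\{x\}$. We require that, for each $E$, its elements take arbitrary values at any $q+1$ points of $X\setminus x$. Such spaces are obtained by multiplying generating sections by real polynomials on $X$ vanishing at $x$.

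Put $V=N\times W$, and let $\Sigma\subset V$ be the closed set of $(E,w)$ for which $\varphi+w$ fails to be injective at some point of $X$. We call such points degenerate. By Stone-Weierstrass, the homology of $\cV$ is the colimit of that of $V\setminus\Sigma$ as $W$ increases. So it suffices to treat the pair $(V\setminus\Sigma,B)$, with a bound on $n$ independent of $W$.

Dimensions in this proof are real, and $v=\dim V$. Let $\mathcal C$ be the direct image of $\kk$ under $W\setminus0\to W$. For a locally compact semialgebraic set $A$ over $V$, with fibre $A_0$ over $0\in W$, put $h^i(A)=H^i_c(A,\mathcal C\otimes\cL)$. There is an exact sequence
$$H_c^{i-\dim W}(A_0,\cL)\to H^i_c(A,\cL)\to h^i(A)\to H_c^{i+1-\dim W}(A_0,\cL),$$
whose first map is multiplication by the Thom class. So $h^i(A)=0$ when $i$ exceeds both $\dim A$ and $\dim A_0+\dim W$. If $A$ is an oriented manifold and $0$ is a regular value, then Poincar\'e duality gives
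\begin{equation}\label{duality}
h^i(A)=H_{\dim A-i}(A,A_0;\cL).
\end{equation}
In particular $h^*(V)=0$, and it suffices to prove that $h^i(\Sigma)=0$ for $i\geq v-q-1$.

Let $\cR\subset V\times\Bary_q(X)$ consist of the triples $(E,w,\mu)$ with $\mu$ supported on degenerate points. The map $\cR\to\Sigma$ is proper. Its fibres are simplices, except over the set $\Sigma'$ where there are more than $q$ degenerate points.

Degeneracy at a given point has codimension $2(r+1)$. So the set of $(E,w)$ with $q+1$ distinct marked degenerate points has dimension at most $v-(q+1)(2r-2)\leq v-2q-2$. Over $\Sigma'$, every smaller set of degenerate points extends to such a tuple. Hence both $\Sigma'$ and its preimage in $\cR$ have dimension at most $v-q-3$. By Lemma \ref{transverse}, their fibres over $0$ satisfy the same bound with $\dim N$ in place of $v$. Stratifying $\Sigma$ compatibly with $\Sigma'$, we conclude that $h^i(\Sigma)\to h^i(\cR)$ is injective for $i\geq v-q-1$.

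Now project $\cR$ to $\Bary_q(X)$, which has dimension at most $5q$. The fibre over a measure with support $S$ is empty if $x\in S$. Otherwise it is stratified by manifolds $A_d$, according to the dimensions $d$ of the kernels at $S$. Each $A_d$ is an affine bundle over $\cH_d$, and $0$ is a regular value on it, with fibre $N_d$. We claim that $h^i(A_d)=0$ for $i\geq v-6q-1$. For all but finitely many $d$ this holds for dimension reasons. For the others it follows, for large $n$, from \eqref{duality} and Proposition \ref{consequences}(ii), applied to the dual of $\cL$. The Leray spectral sequence gives $h^i(\cR)=0$ for $i\geq v-q-1$.
\end{proof}

For $r=2$, the complement of $B$ is a divisor, and there are local systems on $\cV$ which do not come from $N$. The sheaves of colength one in their double dual are dense in this divisor, and they form a $\pr^1$-bundle over $B(n-1)\times(X\setminus x)$. So the divisor is irreducible for large $n$, and the kernel of $\pi_1(B)\to\pi_1(N)$ is normally generated by a single meridian $\gamma$. The first part of the next result is modelled on the Fulton-Deligne proof that the complement of a nodal plane curve has abelian fundamental group \cite{FL}.

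\begin{prop}\label{meridian}
Let $r=2$, fix $q$, and let $n$ be large.
\begin{enumerate}[(i)]
\item The meridian $\gamma$ is central in $\pi_1(B)$.
\item If $\operatorname{char}\kk\neq2$ and $\gamma$ acts by $-1$ on a local system $\cL$, then $H^i(B,\cL)=0$ for $i\leq q$.
\end{enumerate}
\end{prop}

\begin{proof}
The space $B$ is a principal $SL_2$-bundle over the locally free locus $\iota:\fM^\circ\to\fM(n)$. The two have the same fundamental group, and it suffices to prove both statements for $\fM^\circ$. For a local system $\cL$ on $\fM^\circ$, the complex $\cK=R\iota_*\cL$ is deep. Let $S$ consist of $p$ points, and consider $\pi_+:\cZ_S\to\fM(n)$. By Proposition \ref{consequences}(i),
\begin{equation}\label{onhecke}
H^i(\fM^\circ,\cL)=H^i(\fM,\cK)\cong H^i(\cZ_S,\pi_+^*\cK)\quad\text{for }i\leq q.
\end{equation}
Since $\cZ_S$ is smooth, $\pi_+^*\cK$ is deep. Let $\cZ'\subset\cZ_S$ be the closed set where the larger sheaf $E$ is singular at every point of $S$. Each point contributes codimension $d_y(d_y+2)-d_y\geq2$, so $\cZ'$ has codimension at least $2p$.

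Outside $\cZ'$, the kernel $E'$ is isomorphic to $\cO\oplus I_y$ near some $y\in S$. The versal deformation of this singularity is the cokernel of $(z-\alpha,w-\beta,\tau):\cO\to\cO^3$, which is locally free exactly when $\tau\neq0$. By Lemma \ref{transverse}, near $E'$ the open set $\fM^\circ$ is therefore the product of a punctured disc with another space. The loop in the punctured disc is a meridian.

For (ii), the K\"unneth formula now shows that $\pi_+^*\cK$ vanishes outside $\cZ'$. By (D1), the right hand side of \eqref{onhecke} is zero for $i<2p$, and we take $2p>q$.

For (i), take $p=1$. Let $\cL$ be the local system whose stalk at a point is the group algebra of the fundamental group based there, so that monodromy acts by conjugation. The meridian at $y$ is central in the local fundamental group. So it defines a section of $\pi_+^*\iota_*\cL$ outside $\cZ'$. By (D1) this section extends over $\cZ'$, and by \eqref{onhecke} it comes from a global section of $\cL$. Thus the meridian is invariant under conjugation.
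\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} and Corollary \ref{pi1cor}]
We have $\pi_1(\cV)=\pi_1(\tilde\cB_n)$, which is the group of components of the based gauge group. Its map to $\pi_1(N)=H^3(X,\Z)$ is the primary obstruction to deforming a gauge transformation to the identity. So the kernel $\Pi$ is a quotient of $H^4(X,\pi_4(SU(r)))$. This group is trivial for $r\geq3$ and is $\Z/2$ for $r=2$.

If $r\geq3$, then $N\setminus B$ has codimension $r-1\geq2$. So $B$, $\cV$ and $N$ have the same fundamental group, and Proposition \ref{vassiliev} shows that $B\to\cV$ is an asymptotic equivalence.

Let $r=2$. By Proposition \ref{meridian}(i), the kernel of $\pi_1(B)\to\pi_1(N)$ is the cyclic group $\langle\gamma\rangle$. Pull $B$ and $\cV$ back to the universal cover of $N$. Proposition \ref{vassiliev} identifies the first integral homology groups of the resulting covers, so $\langle\gamma\rangle\cong\Pi$. Hence $\pi_1(B)\cong\pi_1(\cV)$, and $\gamma$ is central with $\gamma^2=1$.

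It remains to prove acyclicity. Local systems on which $\gamma$ acts trivially are covered by Proposition \ref{vassiliev}. In characteristic two, every local system is an extension of two of these. In other characteristics, every local system is the sum of one of these and one on which $\gamma$ acts by $-1$.

Let $\cL$ be of the latter kind. Its cohomology on $B$ vanishes in low degrees by Proposition \ref{meridian}(ii). The space $\tilde\cB_n$ is nilpotent \cite{Mo}. So $H^*(\tilde\cB_n,\cL)$ is built, by the spectral sequence of the universal cover, from cohomology groups of $\pi_1(\tilde\cB_n)$ with coefficients on which $\gamma$ acts by $-1$. These vanish, because central elements act trivially on group cohomology. Thus $B\to\cV$ is asymptotically acyclic, and hence an asymptotic equivalence.

This proves the theorem for $\tilde\cI_n\to\tilde\cB_n$. That inclusion is a map of principal $PU(r)$-bundles over $\cI_n\to\cB_n$, so the unframed statement follows. Finally, $\pi_1(\cI_n)$ surjects onto $\pi_1(M)=H_1(X,\Z)$. The kernel is trivial for $r\geq3$ and is generated by $\gamma$ for $r=2$, which gives the corollary.
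\end{proof}

\end{document}
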